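\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}

\title[A density theorem for the bivariate Gaussian]{A density theorem for irregular sampling with the bivariate Gaussian function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In one variable, sampling and interpolation in the Gaussian shift-invariant space are decided by Beurling's densities. In two variables this is false. We show that the density theorem nevertheless holds for all planar sets of finite local complexity in general position. For example, for a square lattice with irrational slope and mesh size outside a set of Hausdorff dimension zero, \emph{every} subset with lower density greater than $1$ is sampling, and \emph{every} subset with upper density less than $1$ is interpolating. The same is true for the subsets of any Delone set of finite type after a generic rotation and dilation. As an application, we characterize by density alone the corresponding semi-regular Gabor frames and Riesz sequences with bivariate Gaussian window.

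The proof rests on a uniqueness theorem for optimal matchings in the plane and on an entropy argument that treats all subsets simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sampling sets}
Let $g_a(x)=e^{-a|x|^2}$, $a>0$, and consider the shift-invariant space
\[
V^2_a(\R^d):=\Big\{f=\sum_{n\in\Z^d}c_n\,g_a(\cdot-n):\ c\in\ell^2(\Z^d)\Big\}.
\]
A separated set $\La\subset\R^d$ is a \emph{sampling set} (SS) for this space if
\[
\sum_{\lambda\in\La}|f(\lambda)|^2\asymp\|f\|_2^2,\qquad f\in V^2_a(\R^d),
\]
and an \emph{interpolating set} (IS) if every sequence in $\ell^2(\La)$ is the restriction to $\La$ of some $f\in V^2_a(\R^d)$. The size of $\La$ is measured by the Beurling densities
\begin{align*}
D^-(\La)&=\liminf_{R\to\infty}\inf_{x\in\R^d}R^{-d}\,\#\big(\La\cap(x+[0,R]^d)\big),\\
D^+(\La)&=\limsup_{R\to\infty}\sup_{x\in\R^d}R^{-d}\,\#\big(\La\cap(x+[0,R]^d)\big).
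\end{align*}
Landau's conditions say that $D^-(\La)\ge1$ for every SS and $D^+(\La)\le1$ for every IS \cite{landau,fghkr}. In one variable, Gr\"ochenig, Romero and St\"ockler proved that they are almost sufficient \cite[Theorems 1.2 and 1.3]{grs}.

\begin{theorem}\label{th_grs}
Let $\La\subset\R$ be separated. If $D^-(\La)>1$, then $\La$ is a SS for $V_a^2(\R)$. If $D^+(\La)<1$, then $\La$ is an IS for $V_a^2(\R)$.
\end{theorem}

In two variables zero sets contain curves, and Theorem \ref{th_grs} breaks down: the lattice $\frac1N\Z\times2\Z$ is not a SS, however large $N$ is. Romero, Ulanovskii and Zlotnikov \cite{ruz} obtained sampling sets with density close to $1$ of the form $U_\theta(\Gamma_1\times\Gamma_2)$, where $U_\theta$ is the rotation by an angle $\theta$ with \emph{rational} slope and each factor $\Gamma_j$ satisfies its own density condition. They also found that parallel lines with \emph{irrational} slope allow stable reconstruction from continuous samples as soon as the family has positive density. Their results do not say how many samples are needed along such lines, and they do not cover sets without a product structure.

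Our first result shows that, for irrational slopes, Theorem \ref{th_grs} generically holds for all subsets of the slanted square lattice.

\begin{theorem}\label{th_square}
Let $\tan\theta\in\R\setminus\Q$. There is a set $E\subset(0,\infty)$ of Hausdorff dimension zero, invariant under multiplication by positive rationals, such that the following holds whenever $a,s>0$ and $as\notin E$. Let $\La$ be an arbitrary subset of $sU_\theta\Z^2$.
\begin{itemize}
\item[(a)] If $D^-(\La)>1$, then $\La$ is a SS for $V^2_a(\R^2)$.
\item[(b)] If $D^+(\La)<1$, then $\La$ is an IS for $V^2_a(\R^2)$.
\end{itemize}
\end{theorem}

The main point is that $E$ does not depend on $\La$. The mesh $s$ may be replaced by $s/N$ for any $N\in\N$, and the samples may be selected with full knowledge of $a$, $s$ and $\theta$. They may leave large holes, form clusters, or lie as close to a zero set as the lattice permits. In particular, for $\Gamma_1,\Gamma_2\subset s\Z$, the configuration $U_\theta(\Gamma_1\times\Gamma_2)$ is a SS whenever
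\[
D^-(\Gamma_1)\,D^-(\Gamma_2)>1 .
\]
Thus a sparse family of lines is compensated exactly by dense sampling along each line.

The hypothesis on $\theta$ is necessary. If the slope is rational, then for all $a$ and all small $s$ the lattice $sU_\theta\Z^2$ has a sublattice of density $>1$ which is not a SS \cite[Theorem 1.2(b)]{ruz}. The strict inequalities are needed as well. Indeed, if $s$ is small, rounding the points of $\Z^2$ to $sU_\theta\Z^2$ gives, by perturbation, a set of density $1$ that is both a SS and an IS. Removing a point destroys the first property, and adding one destroys the second.

\subsection{Sets of finite local complexity}
The ambient set need not be a lattice. We call $X\subset\R^2$ a \emph{grid} if every disc of some fixed radius meets $X$, and every bounded set contains only finitely many points of $X-X$. These are the Delone sets of finite type, or of finite local complexity \cite{lagarias}. Lattices, periodic sets, Meyer sets and the vertex sets of Penrose tilings are grids.

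General position is expressed by an arithmetic condition. We call an additive subgroup $G\subset\R^2$ \emph{non-resonant} if no non-zero symmetric positive semidefinite $2\times 2$ matrix has both columns in $G$. The lattices in Theorem \ref{th_square} are non-resonant, and so is $B\Z^2$ if the entries of the matrix $B$ are linearly independent over $\Q$; see Lemma \ref{lem_nonres}. The following is our main result.

\begin{theorem}\label{th_main}
Let $G\subset\R^2$ be a countable non-resonant group. There is a set $E_G\subset(0,\infty)$ of packing dimension zero, invariant under multiplication by positive rationals, with the following property. Let $a,s>0$ satisfy $as\notin E_G$, let $X$ be a grid with $X-X\subset sG$, and let $\La\subset X$.
\begin{itemize}
\item[(a)] If $D^-(\La)>1$, then $\La$ is a SS for $V^2_a(\R^2)$.
\item[(b)] If $D^+(\La)<1$, then $\La$ is an IS for $V^2_a(\R^2)$.
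\end{itemize}
In both cases the conclusion holds for all translates of $\La$, with uniform constants.
\end{theorem}

A set of packing dimension zero has Hausdorff dimension zero, and it is negligible in the sense of both measure and category. Since any grid can be rotated into non-resonant position, we obtain a statement without arithmetic hypotheses.

\begin{corollary}\label{cor_generic}
Let $X$ be any grid and $a>0$. For all but countably many angles $\theta$, and for all $s>0$ outside a set of Hausdorff dimension zero depending on $\theta$, assertions {\rm(a)} and {\rm(b)} hold for every subset of $sU_\theta X$.
\end{corollary}

Finite local complexity cannot be replaced by separation in Theorem \ref{th_main}. To see this, take $G=U_\theta\Q^2$ and move the points of $\frac1N\Z\times2\Z$ into $sG$ by small displacements that tend to zero at infinity. The resulting set has $\frac1N\Z\times2\Z$ as a weak limit of integer translates, so it is not a SS for any $a$ \cite[Proposition 2.1]{ruz}.

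We do not know whether $E_G$ can be taken to be empty, and the proof does not decide whether a given number belongs to it. For a fixed sampling pattern, however, there are no exceptions among narrow Gaussians.

\begin{theorem}\label{th_narrow}
Let $\La$ be a grid such that $\La-\La$ generates a non-resonant group and $D^-(\La)>1$. Then, for every sufficiently large $a$, all translates of $\La$ are SS for $V^2_a(\R^2)$, with constants independent of the translation.
\end{theorem}

\subsection{Gabor frames}
For $\Delta\subset\R^2\times\R^2$ consider the Gabor system
\[
\mathcal G(g_a,\Delta)=\big\{e^{2\pi i\xi\cdot x}g_a(x-\lambda):(\lambda,\xi)\in\Delta\big\}.
\]
In one variable, the Gaussian system over a separated set is a frame exactly when the lower density exceeds $1$ \cite{lyu,seip,sw}. In two variables there are lattices of density $>1$ over which the Gaussian gives no frame \cite{gl}, and even lattices of density $>1$ over which no window with continuous Zak transform does \cite{dlt}. The positive results near the critical density that we know of rely on a product or triangular structure which reduces the problem to one variable \cite{gro,ruz,gjl}. For transcendental lattices, Luef and Wang \cite{lw} proved the frame property when the density exceeds $2$; see also \cite{ltw}.

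Our sampling theorems give necessary and sufficient conditions for systems with irregular translations.

\begin{theorem}\label{th_gabor}
Let $G$ and $E_G$ be as in Theorem \ref{th_main}, let $s,\beta>0$, and let $\La$ be a subset of a grid $X$ with $X-X\subset sG$.
\begin{itemize}
\item[(a)] If $as/\beta\notin E_G$, then $\mathcal G(g_a,\La\times\beta\Z^2)$ is a frame of $L^2(\R^2)$ if and only if $D^-(\La)>\beta^2$.
\item[(b)] If $as/\beta\notin E_G$, then $\mathcal G(g_a,\La\times\beta\Z^2)$ is a Riesz sequence if and only if $D^+(\La)<\beta^2$.
\item[(c)] If $D^-(\La)>\beta^2$, then $\mathcal G(g_a,\La\times\beta\Z^2)$ is a frame for every sufficiently large $a$.
\end{itemize}
\end{theorem}

\subsection{Organization}
Section \ref{sec_pre} collects notation and two standard tools. The proof then studies finite matrices $(e^{-t|x_n-m|^2})_{n,m}$ as functions of $t$. As $t\to\infty$, their determinants are governed by optimal matchings between sampling points and integer points. In Section \ref{sec_match} we show that non-resonance makes these matchings unique.

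Section \ref{sec_sing} contains the central argument. If the matrix of an $R\times R$ patch has a positive proportion of very small singular values, then the patch determines $t$, up to $O(R^2)$ choices, with precision $e^{-\kappa R^2}$. There are $e^{CR^2}$ patches, too many for a union bound. However, a patch of a stationary configuration carries only $o(R^2)$ bits of information about the law of that configuration, and this forces $t$ into a set of dimension zero. The dimension two is used both here and in Section \ref{sec_match}.

In Section \ref{sec_null} we show that a single null vector of the infinite matrix produces the required proportion of small singular values. The sampling and interpolation theorems are proved in Section \ref{sec_proof}, and Theorem \ref{th_gabor} in Section \ref{sec_gabor}. Section \ref{sec_post} contains the postponed proofs.

Several ingredients have precedents elsewhere. Section \ref{sec_match} parallels the fact that generic points on a tropical curve mark a forest in the dual subdivision \cite{mikhalkin}, although our points satisfy many linear relations and are far from generic. Counting small singular values by means of a determinant is the idea behind L\"uck's approximation theorem \cite{luck}, and it is related to interpolation determinants \cite{laurent}. The information bound is a basic principle of universal coding \cite{davisson}. The facts that we need from these circles of ideas are proved below.

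\section{Preliminaries}\label{sec_pre}
For $R\in\N$ we write $Q_R=\{0,\dots,R-1\}^2$. The \emph{lower asymptotic density} of $P\subset\Z^2$ is
\[
\underline d(P)=\liminf_{L\to\infty}\,(2L+1)^{-2}\,\#\big(P\cap[-L,L]^2\big).
\]
Norms of vectors are $\ell^2$-norms, norms of matrices are operator norms, and singular values are counted with multiplicity. A subset of $\R$ has \emph{packing dimension zero} if, for every $\delta>0$, it is a countable union of bounded sets of upper box dimension at most $\delta$. This property is preserved by dilations and countable unions.

\begin{lemma}\label{lem_nonres}
\begin{itemize}
\item[(i)] If $G$ is non-resonant, then so are its dilates and its $\Q$-linear span, and no non-zero element of $G$ is parallel to a non-zero integer vector.
\item[(ii)] If $G$ is any countable subgroup of $\R^2$, then $U_\theta G$ is non-resonant for all but countably many $\theta$.
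\item[(iii)] The group $U_\theta\Z^2$ is non-resonant if $\tan\theta\in\R\setminus\Q$. So is $B\Z^2$ if the entries of $B$ are linearly independent over $\Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first assertion holds because positive semidefinite matrices form a cone. If $h\in G\setminus\{0\}$ is a positive multiple of $n\in\Z^2$, then the matrix $hn^T$ violates non-resonance.

(ii) Suppose that $P=U_\theta M$ is symmetric, positive semidefinite and non-zero. A direct computation gives
\begin{equation}\label{eq_polar}
(M_{11}+M_{22},\,M_{12}-M_{21})=(\operatorname{tr}P)(\cos\theta,\sin\theta),\qquad \operatorname{tr}P>0 .
\end{equation}
Hence $M$ determines $\theta$ modulo $2\pi$. Only countably many $M$ have columns in $G$.

(iii) The first assertion follows from \eqref{eq_polar}. If $M$ is an integer matrix and $BM$ is symmetric, then $B_{11}M_{12}+B_{12}M_{22}=B_{21}M_{11}+B_{22}M_{21}$, which forces $M=0$.
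\end{proof}

Let $\La\subset\R^2$ be separated. We denote by $W(\La)$ the collection of weak limits of its translates $\La+y_j$, $y_j\in\R^2$, that is, the limits in the sense of vague convergence of counting measures. Every sequence of translates has a weakly convergent subsequence. We use three elementary properties of a set $\La'\in W(\La)$. First, $D^+(\La')\le D^+(\La)$. Second, if all translates of a closed square contain at least $k$ points of $\La$, then they contain at least $k$ points of $\La'$. Third, if $\La$ lies in a grid $X$, then $\La'$ lies in a grid $X'\in W(X)$, and $X'-X'\subset X-X$ because $X-X$ is closed.

Consider the matrix
\[
A_\La=\big(g_a(\lambda-n)\big)_{\lambda\in\La,\,n\in\Z^2}.
\]
By Schur's test, the operators $A_{\La+y}$, $y\in\R^2$, are uniformly bounded. The integer shifts of $g_a$ form a Riesz sequence. Hence $\La$ is a SS if and only if $A_\La$ is bounded below, and an IS if and only if $A_\La^T$ is bounded below. We call a sequence $(c_v)$, indexed by a separated set, \emph{moderate} if $|c_v|\le Ce^{|v|}$ for some $C$. The following is a version of Beurling's compactness principle \cite{beurling}; cf.\ \cite[Theorem 3.1]{grs}.

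\begin{proposition}\label{prop_weak}
Let $\La\subset\R^2$ be separated and $a>0$.
\begin{itemize}
\item[(a)] If for every $\La'\in W(\La)$ the equation $A_{\La'}c=0$ has no non-zero moderate solution, then the operators $A_{\La+y}$, $y\in\R^2$, are uniformly bounded below.
\item[(b)] The same is true with $A^T$ in place of $A$.
\end{itemize}
\end{proposition}

We also need a standard minimum modulus estimate.

\begin{lemma}\label{lem_min}
Let $I$ be a compact interval, $t_0<\min I$, $t_1\ge\max I$, and $C_0>0$. There is $C_1>0$ with the following property. Suppose that $N\ge1$, $\Phi$ is entire, and
\[
|\Phi(z)|\le e^{C_0N}\ \text{ for }\operatorname{Re}z\ge t_0,\qquad |\Phi(t_1)|\ge e^{-C_0N}.
\]
Then, for every $\delta\in(0,1)$, the set $\{t\in I:|\Phi(t)|<(\delta/e)^{C_1N}\}$ is covered by at most $C_1N$ intervals of length $2\delta$.
\end{lemma}

Both statements are proved in Section \ref{sec_post}.

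\section{Uniqueness of optimal matchings}\label{sec_match}

\begin{theorem}\label{th_match}
Let $G$ be non-resonant. Let $Y\subset\R^2$ and $Z\subset\Z^2$ be finite sets of equal cardinality, with $Y-Y\subset G$. Then exactly one bijection $\psi:Z\to Y$ minimizes $\sum_{n\in Z}|\psi(n)-n|^2$.
\end{theorem}

\begin{proof}
The minimizers are the maximizers of $\sum_n\psi(n)\cdot n$. By linear programming duality for the assignment problem, there are functions $u:Y\to\R$ and $v:Z\to\R$ such that
\[
y\cdot n\le u(y)+v(n),\qquad y\in Y,\ n\in Z,
\]
with equality for every pair $(\psi(n),n)$ of every optimal bijection. Join $y$ to $n$ whenever equality holds. Two distinct optimal bijections would produce a cycle in this bipartite graph, so it suffices to show that there are no cycles.

Suppose otherwise, and let $y_1,n_1,y_2,n_2,\dots,y_k,n_k$ be a shortest cycle, where $k\ge2$ and indices are taken modulo $k$. Set
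\[
\ell_j(x)=x\cdot n_j-v(n_j),\qquad \varphi=\max_{1\le j\le k}\ell_j .
\]
A shortest cycle has no chords. Therefore $\varphi(y_j)=u(y_j)$, and
\begin{equation}\label{eq_chord}
\ell_i(y_j)=\varphi(y_j)\iff i\in\{j-1,j\}.
\end{equation}
If $k=2$, then $\ell_1-\ell_2$ vanishes at $y_1$ and $y_2$. Thus $y_1-y_2$ is orthogonal to $n_1-n_2$ and hence parallel to an integer vector, contrary to Lemma \ref{lem_nonres}(i).

Let $k\ge3$, and let $I_j$ be the open segment from $y_j$ to $y_{j+1}$. By \eqref{eq_chord}, for $i\ne j$ the affine function $\ell_j-\ell_i$ is non-negative at both endpoints of $I_j$ and positive at one of them at least. Hence, in a neighborhood of $I_j$, the maximum defining $\varphi$ is attained only by $\ell_j$. It follows that the segments $I_j$ are pairwise disjoint and contain none of the points $y_i$. Consequently $y_1\dots y_k$ is a simple closed polygon. Let $\Omega$ be the domain that it bounds.

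Let $\varphi_\delta$ be the convolution of $\varphi$ with a non-negative mollifier at scale $\delta$. These functions are smooth and convex. Their gradients are uniformly bounded and converge to $n_j$ on $I_j$ as $\delta\to0$. Denote by $\mathbf n$ the outer unit normal of $\Omega$ and set $J=U_{\pi/2}$. By the divergence theorem, the Hessians satisfy
\[
\int_\Omega D^2\varphi_\delta\,dx=\int_{\partial\Omega}\mathbf n\,(\nabla\varphi_\delta)^T\,ds\ \longrightarrow\ P:=\pm\sum_{j=1}^kJ(y_{j+1}-y_j)\,n_j^T ,
\]
where the sign depends on the orientation of the polygon. Thus $P$ is symmetric and positive semidefinite, and so is
\[
J^TPJ=\pm\sum_{j=1}^k(y_{j+1}-y_j)\,(n_j^TJ).
\]
The columns of this matrix belong to $G$. By non-resonance, $P=0$.

Since $D^2\varphi_\delta$ is positive semidefinite, we conclude that $D^2\varphi_\delta\to0$ in $L^1(\Omega)$. Hence $\varphi$ is affine on the connected set $\Omega$. This is impossible, because $\nabla\varphi=n_1$ near $I_1$ and $\nabla\varphi=n_2\neq n_1$ near $I_2$.
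\end{proof}

\section{Singular parameters}\label{sec_sing}
In this section and the next, $G$ is a non-resonant group, $T\in\N$, and $F\subset G$ is finite. Let $e_1,e_2$ be the standard basis of $\Z^2$. An \emph{array of type $(T,F)$} is a pair $(x,Z)$, where $Z\subset\Z^2$ and $x:\Z^2\to\R^2$ is injective on $Z$ and satisfies
\[
|x_n-n|\le T,\qquad x_{n+e_1}-x_n\in F,\qquad x_{n+e_2}-x_n\in F,\qquad n\in\Z^2 .
\]
All differences $x_n-x_m$ then belong to $G$, and only finitely many of them lie in any bounded set. For $Q\subset\Z^2$ we set
\[
M_Q(z)=\big(e^{-z|x_n-m|^2}\big)_{n,m\in Z\cap Q}.
\]
By Schur's test, for $\operatorname{Re}z\ge t_0>0$,
\begin{equation}\label{eq_schur}
\|M_Q(z)\|\le K(t_0):=\sum_{h\in\Z^2}e^{-t_0(|h|-T)_+^2}.
\end{equation}
Note that $K(t_0)\ge1$.

The \emph{code} of an array is the configuration
\[
\omega_n=\big(x_{n+e_1}-x_n,\ x_{n+e_2}-x_n,\ 1_Z(n)\big),\qquad n\in\Z^2,
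\]
with values in the finite alphabet $\cA=F\times F\times\{0,1\}$. For $k\in\Z^2$, the shifted array $(x_{\cdot+k}-k,Z-k)$ has the same type and has code $\omega_{\cdot+k}$. Its matrix on $Q$ is the matrix $M_{k+Q}$ of the original array.

If the codes of two arrays $(x,Z)$ and $(x',Z')$ agree on $Q_R$, then $Z\cap Q_R=Z'\cap Q_R$ and $x'_n=x_n+y$ on $Q_R$, for some $|y|\le2T$. In that case
\begin{equation}\label{eq_gauge}
|x_n'-m|^2=|x_n-m|^2+\big(2x_n\cdot y+|y|^2\big)-2m\cdot y,\qquad n,m\in Q_R .
\end{equation}

Let $0<\eps\le1$. We say that $M_{k+Q_R}(t)$ is \emph{$\eps$-degenerate} if at least $\eps R^2$ of its singular values are $\le e^{-\eps tR^2}$. Let $S(T,F,\eps)$ be the set of all $t>0$ for which there is an array of type $(T,F)$ such that
\begin{equation}\label{eq_singular}
\underline d\big(\{k\in\Z^2:M_{k+Q_R}(t)\text{ is $\eps$-degenerate}\}\big)\ge\eps
\end{equation}
for every integer $R\ge1/\eps$. This set increases as $\eps$ decreases.

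\begin{theorem}\label{th_sing}
The set $S(T,F,\eps)$ is bounded and has packing dimension zero.
\end{theorem}

We begin with two lower bounds for large $t$. All constants in this section may depend on $(T,F)$, but not on the array.

\begin{lemma}\label{lem_det}
For every $r\in\N$ there is $\tau(r)$ such that
\[
|\det M_Q(t)|\ge\tfrac12e^{-tT^2r^2},\qquad t\ge\tau(r),
\]
whenever $Q$ is contained in a translate of $Q_r$. {\rm(}The empty determinant is $1$.{\rm)}
\end{lemma}

\begin{proof}
After a shift we may assume that $Q\subset Q_r$. We have
\[
\det M_Q(t)=\sum_\psi\operatorname{sgn}(\psi)\,e^{-tC(\psi)},\qquad C(\psi)=\sum_{n\in Z\cap Q}|x_{\psi(n)}-n|^2,
\]
where $\psi$ runs over the permutations of $Z\cap Q$. By Theorem \ref{th_match}, the minimum of $C$ is attained only once, and it is at most $C(\mathrm{id})\le T^2r^2$. By \eqref{eq_gauge}, the differences $C(\psi)-C(\psi')$ depend only on $Q$ and on the code on $Q_r$, for which there are finitely many possibilities. Hence all non-minimal values exceed the minimum by at least some $\gamma_r>0$, and
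\[
|\det M_Q(t)|\ge e^{-t\min C}\big(1-(r^2)!\,e^{-t\gamma_r}\big).
\]
The lemma follows.
\end{proof}

We have no control of $\tau(r)$ as $r\to\infty$. The next lemma provides a value of $t$ that works at all large scales, at the price of discarding a small proportion of the singular values.

\begin{lemma}\label{lem_bulk}
Let $\eps>0$. There is $r\in\N$ such that, for every sufficiently large $t$, there exists $\sigma\in(0,1)$ with the following property: for all $R\ge r$ and all arrays of type $(T,F)$, at most $\eps R^2/2$ singular values of $M_{Q_R}(t)$ are smaller than $\sigma$.
\end{lemma}

\begin{proof}
Set $L=16(T^2+1)/\eps$, and choose integers $\ell\ge T+\sqrt{L+1}$ and $r\ge64\ell/\eps$. Partition $\Z^2$ into the blocks $rk+Q_r$, $k\in\Z^2$. At most $4R^2/r^2$ of them meet $Q_R$. Write
\[
M_{Q_R}(t)=M'+M''+M''',
\]
where $M'$ keeps the entries with $n,m$ in the same block, $M''$ keeps the entries with $n,m$ in different blocks and $|n-m|\le\ell$, and $M'''$ keeps the rest. Let $t\ge\max\{1,\tau(r),\log(2K(1))\}$.

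If a diagonal block of $M'$ has $j$ singular values below $e^{-tL}$, then Lemma \ref{lem_det} and \eqref{eq_schur} give
\[
\tfrac12e^{-tT^2r^2}\le K(1)^{r^2}e^{-tLj},
\]
so that $j\le(T^2+1)r^2/L=\eps r^2/16$. Hence $M'$ has at most $\eps R^2/4$ singular values below $e^{-tL}$.

Each block contributes at most $4\ell r$ non-zero rows to $M''$. Therefore the rank of $M''$ is at most $16\ell R^2/r\le\eps R^2/4$. Finally, for all large $t$,
\[
\|M'''\|\le\sum_{|h|>\ell}e^{-t(|h|-T)^2}\le K(1)e^{-(t-1)(L+1)}\le\tfrac12e^{-tL}.
\]
Thus $\|M_{Q_R}(t)c\|\ge\frac12e^{-tL}\|c\|$ on a subspace of codimension at most $\eps R^2/2$, and we may take $\sigma=\frac12e^{-tL}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_sing}]
Write $S=S(T,F,\eps)$.

\smallskip\noindent{\bf Step 1} (boundedness). Fix an integer $R$ with $\eps^2R^2\ge T^2+1$. If $t\in S$ and $t\ge\max\{1,\tau(R)\}$, then some matrix $M_{k+Q_R}(t)$ is $\eps$-degenerate, and
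\[
\tfrac12e^{-tT^2R^2}\le|\det M_{k+Q_R}(t)|\le K(1)^{R^2}e^{-\eps^2tR^4}.
\]
This gives $t\le\log(2K(1))$. Hence $S$ is bounded.

\smallskip\noindent{\bf Step 2} (a patch almost determines the parameter). Fix a compact interval $I\subset(0,\infty)$. For $w\in\cA^{Q_R}$, let $S(w)$ be the set of $t\in I$ such that $M_{Q_R}(t)$ is $\eps$-degenerate for some array whose code equals $w$ on $Q_R$. We claim that there are $C_1,\kappa>0$ and $R_0\ge1/\eps$ such that, for all $R\ge R_0$ and all $w\in\cA^{Q_R}$,
\begin{equation}\label{eq_cover}
S(w)\text{ is covered by at most }C_1R^2\text{ intervals of length }e^{-\kappa R^2}.
\end{equation}

Set $t_0=\frac12\min I$. Choose $t_1\ge\max I$ for which Lemma \ref{lem_bulk} applies, and let $\sigma$ be the corresponding constant. We may assume that $S(w)\ne\emptyset$. Fix one array with code $w$ on $Q_R$. Let $M(z)$ be its matrix on $Q_R$, and let $N\le R^2$ be the size of this matrix.

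By \eqref{eq_gauge}, the matrix at $t>0$ of any other such array is obtained from $M(t)$ by multiplication on both sides with diagonal matrices whose diagonal entries lie in $[e^{-CtR},e^{CtR}]$, where $C=C(T)$. Hence, if $R$ is large and $t\in S(w)$, then at least $\eps R^2$ singular values of $M(t)$ are $\le e^{-\eps t_0R^2}$.

Let $k=N-\lfloor\eps R^2/2\rfloor$. The entries of the exterior power $\bigwedge^kM(z)$ are the minors of order $k$ of $M(z)$. Its size is at most $2^N$, and its norm is the product of the $k$ largest singular values of $M(z)$. At $z=t_1$ this norm is at least $\sigma^k$. So there is a minor $\Phi(z)$ of order $k$ with
\[
|\Phi(t_1)|\ge(\sigma/2)^{R^2}.
\]
The function $\Phi$ is entire, and $|\Phi(z)|\le K(t_0)^{R^2}$ for $\operatorname{Re}z\ge t_0$. If $t\in S(w)$, then at least $\eps R^2/2$ of the $k$ largest singular values of $M(t)$ are $\le e^{-\eps t_0R^2}$, and therefore
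\[
|\Phi(t)|\le K(t_0)^{R^2}e^{-\eps^2t_0R^4/2}.
\]
We apply Lemma \ref{lem_min} with $R^2$ in place of $N$. Its constant $C_1$ is independent of $R$ and $w$. Taking $\kappa=\eps^2t_0/(4C_1)$ and $2\delta=e^{-\kappa R^2}$, we obtain \eqref{eq_cover} for large $R$.

\smallskip\noindent{\bf Step 3} (stationary measures). Let $t\in S\cap I$, and let $\omega$ be the code of an array satisfying \eqref{eq_singular}. Let $\mu^t$ be a weak-$*$ limit point, as $L\to\infty$, of the averages of the point masses at $\omega_{\cdot+k}$ over $k\in\Z^2\cap[-L,L]^2$. This is a shift-invariant probability measure on $\cA^{\Z^2}$. Denote its marginal on $\cA^{Q_R}$ by $\mu^t_R$, and set
\[
\mathcal W_R(t)=\{w\in\cA^{Q_R}:t\in S(w)\}.
\]
By \eqref{eq_singular},
\begin{equation}\label{eq_mass}
\mu^t_R(\mathcal W_R(t))\ge\eps,\qquad R\ge R_0 .
\end{equation}
Write $H(\mu)=-\sum_w\mu(w)\log\mu(w)$, and let $h(t)=\inf_{R\in\N}R^{-2}H(\mu^t_R)$.

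Fix $\eta>0$. For $r\in\N$ and a probability vector $\pi$ on $\cA^{Q_r}$ with positive rational entries, let $S_{r,\pi}$ be the set of $t\in S\cap I$ such that
\begin{equation}\label{eq_code}
-\sum_{w\in\cA^{Q_r}}\mu^t_r(w)\log\pi(w)<(h(t)+\eta)\,r^2 .
\end{equation}
These countably many sets cover $S\cap I$. Indeed, given $t$, choose $r$ with $H(\mu_r^t)<(h(t)+\eta)r^2$, and then choose $\pi$ close to $\mu^t_r$.

\smallskip\noindent{\bf Step 4} (counting). Fix $r$ and $\pi$, and let $R\ge R_0$ be a multiple of $r$. Tile $Q_R$ by $(R/r)^2$ translates of $Q_r$, and let $\pi_R$ be the product of the corresponding copies of $\pi$. Let $t\in S_{r,\pi}$. By the invariance of $\mu^t$, by \eqref{eq_code} and by the definition of $h(t)$,
\[
\sum_w\mu^t_R(w)\log\frac{\mu^t_R(w)}{\pi_R(w)}\le-H(\mu_R^t)+(h(t)+\eta)R^2\le\eta R^2 .
\]
On the other hand, apply the log-sum inequality to $\mathcal W_R(t)$ and to its complement. It shows that the left-hand side is at least
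\[
\mu^t_R(\mathcal W_R(t))\,\log\frac1{\pi_R(\mathcal W_R(t))}-\log2 .
\]
Together with \eqref{eq_mass}, this gives
\begin{equation}\label{eq_large}
\pi_R(\mathcal W_R(t))\ge2^{-1/\eps}e^{-\eta R^2/\eps},\qquad t\in S_{r,\pi}.
\end{equation}

Now let $\Theta\subset S_{r,\pi}$ be a set whose points have mutual distances greater than $e^{-\kappa R^2}$. By \eqref{eq_cover}, each $w$ belongs to $\mathcal W_R(t)$ for at most $C_1R^2$ values $t\in\Theta$. Summing \eqref{eq_large} over $\Theta$, we get
\[
\#\Theta\le 2^{1/\eps}\,C_1R^2\,e^{\eta R^2/\eps}.
\]
If $\Theta$ is maximal, then $S_{r,\pi}$ is covered by $\#\Theta$ intervals of length $2e^{-\kappa R^2}$. The ratio of consecutive admissible values of $R^2$ tends to $1$, so $S_{r,\pi}$ has upper box dimension at most $\eta/(\eps\kappa)$. Since $\kappa$ does not depend on $\eta$, the set $S\cap I$ has packing dimension zero. As $I$ was arbitrary, so does $S$.
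\end{proof}

\section{Non-uniqueness and localized null vectors}\label{sec_null}
We first show that many localized null vectors make a parameter singular.

\begin{lemma}\label{lem_null}
Given $T\in\N$ and $B,\eta,\delta,t_0>0$, there is $\eps>0$ with the following property. Let $(x,Z)$ be an array of type $(T,F)$, let $t\ge t_0$, and let $M$ be either $M_{\Z^2}(t)$ or its transpose. Suppose that $P\subset Z$, $\underline d(P)\ge\delta$, and that for every $p\in P$ there is $c^p\in\ell^2(Z)$ with
\[
Mc^p=0,\qquad c^p_p=1,\qquad |c^p_n|\le e^{t(B-\eta|n-p|^2)},\quad n\in Z .
\]
Then $t\in S(T,F,\eps)$.
\end{lemma}

\begin{proof}
Choose $D\in\N$ with $\eta D^2\ge2B$ and $\sum_{h\in\Z^2,\,|h|\ge D}e^{-t_0\eta|h|^2/2}\le\frac12$. Then
\begin{equation}\label{eq_tail}
|c^p_n|\le e^{-t\eta|n-p|^2/2},\qquad |n-p|\ge D .
\end{equation}
Let $P'$ be a maximal subset of $P$ with mutual distances at least $D$. It satisfies $\underline d(P')\ge\delta':=\delta/(2D+1)^2$.

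Let $R\ge4D$, and let $Q^*$ be the set of points of $Q_R$ at distance at least $R/4$ from $\Z^2\setminus Q_R$. We have $\#Q^*\ge R^2/4$. Set $P_k=P'\cap(k+Q^*)$. Then $\#P_k\le R^2$, and the averages of $\#P_k$ over $k\in\Z^2\cap[-L,L]^2$ have lower limit at least $\delta'R^2/4$. Hence
\begin{equation}\label{eq_many}
\underline d\big(\{k:\#P_k\ge\delta'R^2/8\}\big)\ge\delta'/8 .
\end{equation}

Fix $k$, write $Q=k+Q_R$, and consider $c=\sum_{p\in P_k}\alpha_p\,c^p1_Q$. By \eqref{eq_tail} and Schur's test, the matrix $(c^p_{q})_{q,p\in P_k}$ differs from the identity by at most $\frac12$ in norm. Therefore $\|c\|\ge\frac12\|\alpha\|$. Moreover, for $p\in P_k$, \eqref{eq_tail} gives
\[
\|M(c^p1_Q)\|=\|M(c^p1_{Z\setminus Q})\|\le K(t_0)\,e^{-t\eta R^2/64}.
\]
Consequently,
\[
\|Mc\|\le2RK(t_0)\,e^{-t\eta R^2/64}\,\|c\|\le e^{-t\eta R^2/100}\,\|c\|,
\]
provided that $R$ exceeds a constant depending only on $T,\eta,t_0$. The vectors $c$ form a space of dimension $\#P_k$ and are supported in $Q$. So at least $\#P_k$ singular values of $M_Q(t)$ are $\le e^{-t\eta R^2/100}$. In view of \eqref{eq_many}, the lemma follows.
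\end{proof}

Next we produce such a family from a single null vector that has some extra decay. Let $Y\subset\R^2$ be separated, let $t,\gamma>0$, and let $b:Y\to\mathbb C$ satisfy
\begin{equation}\label{eq_decay}
b\ne0,\qquad |b_v|\le Ce^{-(1+2\gamma)t|v|^2},\quad v\in Y .
\end{equation}
We extend $b$ by zero outside $Y$ and set
\[
f_b(y)=\sum_{v\in Y}b_v\,e^{2tv\cdot y},\qquad y\in\R^2 .
\]
For each $\xi\in\R^2$, choose a point $\nu(\xi)\in Y$ that maximizes
\[
v\mapsto|b_v|\exp\big\{t\big((1+\gamma)|v|^2+2\xi\cdot v\big)\big\},
\]
and let $\zeta(\xi)=\xi+(1+\gamma)\nu(\xi)$. Part (iii) below is Minty's familiar observation on monotone maps.

\begin{lemma}\label{lem_tilt}
Write $\nu=\nu(\xi)$ and $\zeta=\zeta(\xi)$. Then the following hold.
\begin{itemize}
\item[(i)] $|b_{\nu+h}/b_\nu|\le\exp\{-t((1+\gamma)|h|^2+2\zeta\cdot h)\}$ for all $h\in\R^2$.
\item[(ii)] $|\nu(\xi)|\le3|\xi|/\gamma$ if $|\xi|$ is sufficiently large.
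\item[(iii)] $|\zeta(\xi)-\zeta(\xi')|\ge|\xi-\xi'|$ for all $\xi,\xi'\in\R^2$.
\item[(iv)] Let $q\in\R^2$ with $|q-\zeta|\le1$, and set $d_h=(b_{\nu+h}/b_\nu)\,e^{t|h|^2+2tq\cdot h}$. Then $d_0=1$, $|d_h|\le e^{t(2/\gamma-\gamma|h|^2/2)}$, and
\[
\sum_hd_h\,e^{-t|q+h-y|^2}=0\qquad\text{whenever }f_b(y)=0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) restates the maximality of $\nu$. Comparing $\nu$ with a fixed point of the support of $b$ and using \eqref{eq_decay}, we get $\gamma|\nu|^2\le2|\xi||\nu|+C'(1+|\xi|)$, which implies (ii). The maximality of $\nu(\xi)$ and of $\nu(\xi')$ gives $(\nu(\xi)-\nu(\xi'))\cdot(\xi-\xi')\ge0$, and (iii) follows.

For (iv), part (i) yields $|d_h|\le e^{t(2|h|-\gamma|h|^2)}$, and $2|h|\le2/\gamma+\gamma|h|^2/2$. Finally,
\[
\sum_hd_h\,e^{-t|q+h-y|^2}=b_\nu^{-1}\,e^{-t|q-y|^2-2t\nu\cdot y}\,f_b(y).\qedhere
\]
\end{proof}

The following proposition will be used for sampling.

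\begin{proposition}\label{prop_samp}
Given $T\in\N$ and $\gamma,t_0>0$, there is $\eps>0$ with the following property. Let $t\ge t_0$, and let $(x,\Z^2)$ be an array of type $(T,F)$. Suppose that $b:\Z^2\to\mathbb C$ satisfies \eqref{eq_decay} and that $f_b(x_n)=0$ for all $n\in\Z^2$. Then $t\in S(T,F,\eps)$.
\end{proposition}

\begin{proof}
For $\xi\in2\Z^2$, let $p(\xi)$ be an integer point nearest to $\zeta(\xi)$. By Lemma \ref{lem_tilt}(iii) these points are distinct. By part (ii), $|p(\xi)|\le C_\gamma|\xi|$ for large $|\xi|$, where $C_\gamma$ depends only on $\gamma$. So they form a set $P$ with $\underline d(P)\ge\delta$, where $\delta>0$ depends only on $\gamma$.

For $p=p(\xi)$, apply Lemma \ref{lem_tilt}(iv) with $q=p$ and $y=x_n$, and set $c^p_{p+h}=d_h$. Then $M_{\Z^2}(t)c^p=0$, and Lemma \ref{lem_null} applies with $B=2/\gamma$ and $\eta=\gamma/2$.
\end{proof}

For interpolation the null vector lives on an irregular set and cannot be translated. We must show instead that the points $\nu(\xi)$ themselves have positive density. The end of Step 1 below adapts the argument of \cite[Theorem 3.1(i)]{ruz}.

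\begin{proposition}\label{prop_int}
Let $(x,Z)$ be an array of type $(T,F)$, and let $Y=\{x_n:n\in Z\}$. Suppose that $b:Y\to\mathbb C$ satisfies \eqref{eq_decay} and that $f_b$ vanishes on $\Z^2$. Then $t\in S(T,F,\eps)$ for some $\eps>0$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1}. We claim that the fibers of the map $\nu$ have uniformly bounded diameters. Suppose, on the contrary, that
\[
\nu(\xi_j)=\nu(\xi_j')=:\nu_j,\qquad|\xi_j-\xi'_j|\to\infty,\qquad\frac{\xi_j-\xi_j'}{|\xi_j-\xi_j'|}\to u .
\]
Let $m_j$ be an integer point nearest to $\frac12(\zeta(\xi_j)+\zeta(\xi_j'))$, and define
\[
b^j_h=\frac{b_{\nu_j+h}}{b_{\nu_j}}\,e^{2tm_j\cdot h},\qquad h\in Y-Y .
\]
Then $b_0^j=1$. Since $f_b(n+m_j)=0$, we have $\sum_hb^j_he^{2th\cdot n}=0$ for all $n\in\Z^2$. Note that $\zeta(\xi_j)-\zeta(\xi'_j)=\xi_j-\xi_j'$. Applying Lemma \ref{lem_tilt}(i) at both $\xi_j$ and $\xi_j'$ and taking the better bound, we obtain
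\begin{equation}\label{eq_squeeze}
|b^j_h|\le\exp\big\{-t\big(|h|^2-2|h|+|(\xi_j-\xi_j')\cdot h|\big)\big\}.
\end{equation}

Pass to a subsequence along which $b^j$ converges pointwise on the locally finite set $Y-Y$, and call the limit $b^*$. By \eqref{eq_squeeze}, $b^*$ has Gaussian decay and is supported on the line $u^\perp$. The supports of the $b^j$ are uniformly separated. Hence the support of $b^*$ is separated, and we may pass to the limit in the sums:
\[
b^*_0=1,\qquad\sum_hb^*_h\,e^{2th\cdot n}=0,\quad n\in\Z^2 .
\]
In particular, the support of $b^*$ contains a non-zero vector, which belongs to $G$. Let $\mathbf v$ be a unit vector in $u^\perp$. By Lemma \ref{lem_nonres}(i), $\mathbf v$ has irrational slope, so $\mathbf v\cdot\Z^2$ is dense in $\R$. The entire function $z\mapsto\sum_hb^*_he^{2t(h\cdot\mathbf v)z}$ vanishes on this set, and hence identically. On the imaginary axis, however, it is an absolutely convergent trigonometric series with distinct frequencies, whose mean value is $b_0^*=1$. This contradiction proves the claim.

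\smallskip\noindent{\bf Step 2}. By Step 1, $\nu$ is injective on $L\Z^2$ for some $L>0$. For $\xi\in L\Z^2$, let $p(\xi)\in Z$ be defined by $x_{p(\xi)}=\nu(\xi)$. By Lemma \ref{lem_tilt}(ii), these points form a set $P$ with $\underline d(P)>0$.

Given $p=p(\xi)$, choose $k\in\Z^2$ with $|x_p+k-\zeta(\xi)|\le1$. Apply Lemma \ref{lem_tilt}(iv) with $q=x_p+k$ and $y=m+k$, $m\in\Z^2$. The sequence $c^p_n=d_{x_n-x_p}$, $n\in Z$, satisfies $c^p_p=1$ and
\[
\sum_{n\in Z}c^p_n\,e^{-t|x_n-m|^2}=0,\qquad m\in\Z^2 .
\]
Since $|x_n-x_p|^2\ge\frac12|n-p|^2-4T^2$, Lemma \ref{lem_null} applies to the transpose of $M_{\Z^2}(t)$, with $B=2/\gamma+2\gamma T^2$ and $\eta=\gamma/4$.
\end{proof}

\section{Proof of Theorem \ref{th_main}}\label{sec_proof}
By Lemma \ref{lem_nonres}(i), we may replace $G$ by its $\Q$-linear span. Let $S$ be the union of the sets $S(T,F,1/j)$ over all $T,j\in\N$ and all finite $F\subset G$. Define
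\[
E_G=\{qt:\ q\in\Q,\ q>0,\ t\in S\}.
\]
Since $G$ is countable, Theorem \ref{th_sing} shows that $E_G$ has packing dimension zero. Let $a,s,X,\La$ be as in the statement. If $\rho>0$ and $\rho s\in\Q$, then
\begin{equation}\label{eq_rescale}
\rho(X-X)\subset G\qquad\text{and}\qquad t:=a/\rho\notin S,
\end{equation}
the latter because $(\rho s)t=as\notin E_G$.

\smallskip\noindent{\bf Part (a)}. Choose $\rho>1$ with $\rho s\in\Q$ and $D^-(\rho\La)>1$. Choose $\ell\in\N$ so large that every translate of $[0,\ell-1]^2$ contains at least $\ell^2$ points of $\rho\La$. Set
\[
T=2\ell,\qquad F=\{h\in\rho(X-X):|h|\le2T+1\},\qquad\gamma=(\rho-1)/3 .
\]
We verify the hypothesis of Proposition \ref{prop_weak}(a). Let $\La'\in W(\La)$. Each square $\ell k+[0,\ell)^2$, $k\in\Z^2$, contains exactly $\ell^2$ integer points and at least $\ell^2$ points of $\rho\La'$. Matching within each square, we obtain an injection $x:\Z^2\to\rho\La'$ such that $(x,\Z^2)$ is an array of type $(T,F)$.

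Suppose that $A_{\La'}c=0$ for a non-zero moderate sequence $c$, and set $b_n=c_ne^{-a|n|^2}$. Since $a=(1+3\gamma)t$, the sequence $b$ satisfies \eqref{eq_decay}. Moreover,
\[
f_b(\rho\lambda)=e^{a|\lambda|^2}\sum_{n\in\Z^2}c_ne^{-a|\lambda-n|^2}=0,\qquad\lambda\in\La' .
\]
By Proposition \ref{prop_samp}, $t\in S$. This contradicts \eqref{eq_rescale}.

\smallskip\noindent{\bf Part (b)}. Choose $0<\rho<1$ with $\rho s\in\Q$ and $D^+(\rho\La)<1$, and set $\gamma=(1/\rho-1)/3$. We verify the hypothesis of Proposition \ref{prop_weak}(b). Let $\La'\in W(\La)$, and let $X'\supset\La'$ be a grid with $X'-X'\subset X-X$.

If $\ell\in\N$ is large, then each square $\ell k+[0,\ell)^2$ contains at most $\ell^2$ points of $Y:=\rho\La'$. So there are a set $Z\subset\Z^2$ and a bijection $n\mapsto x_n$ from $Z$ onto $Y$ with $|x_n-n|\le2\ell$. For $n\notin Z$, let $x_n$ be a point of $\rho X'$ nearest to $n$. Then $(x,Z)$ is an array of type $(T,F)$ for some $T\in\N$ and some finite $F\subset\rho(X-X)$.

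Suppose that $A^T_{\La'}c=0$ for a non-zero moderate sequence $c$, and set $b_{\rho\lambda}=c_\lambda e^{-a|\lambda|^2}$. Since $a|\lambda|^2=(1+3\gamma)t|\rho\lambda|^2$, the sequence $b$ satisfies \eqref{eq_decay}. Moreover,
\[
f_b(n)=e^{a|n|^2}\sum_{\lambda\in\La'}c_\lambda e^{-a|\lambda-n|^2}=0,\qquad n\in\Z^2 .
\]
By Proposition \ref{prop_int}, $t\in S$, again contrary to \eqref{eq_rescale}. \qed

\begin{proof}[Proof of Theorem \ref{th_square} and Corollary \ref{cor_generic}]
For the theorem, apply Theorem \ref{th_main} to $G=U_\theta\Z^2$, which is non-resonant by Lemma \ref{lem_nonres}(iii). For the corollary, apply it to $G=U_\theta G_0$, where $G_0$ is the countable group generated by $X-X$, and use Lemma \ref{lem_nonres}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_narrow}]
We repeat Part (a) with $X=\La$, $s=1$, and $G$ the $\Q$-linear span of $\La-\La$. The data $\rho,T,F,\gamma$ do not depend on $a$. Let $\eps$ be given by Proposition \ref{prop_samp} for $t_0=1$. If the conclusion fails for some $a\ge\rho$, then the argument shows that $a/\rho\in S(T,F,\eps)$. This set is bounded by Theorem \ref{th_sing}.
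\end{proof}

\section{Gabor frames with irregular translations}\label{sec_gabor}
Necessity follows from the non-uniform Balian--Low theorem. It is due to Ascensi, Feichtinger and Kaiblinger \cite{afk} for frames, and to Gr\"ochenig, Ortega-Cerd\`a and Romero for Riesz sequences. We quote a special case of \cite[Corollary 1.2]{gor}.

\begin{proposition}\label{prop_bl}
Let $\Delta\subset\R^4$. If $\mathcal G(g_a,\Delta)$ is a frame of $L^2(\R^2)$, then $D^-(\Delta)>1$. If it is a Riesz sequence, then $D^+(\Delta)<1$.
\end{proposition}

For sufficiency we use the usual fiberization of Gabor systems; cf.\ \cite[Section 2]{grs}.

\begin{proof}[Proof of Theorem \ref{th_gabor}]
The dilation $f\mapsto f(\cdot/\beta)$ maps $\mathcal G(g_a,\La\times\beta\Z^2)$ onto $\mathcal G(g_{a/\beta^2},\beta\La\times\Z^2)$, and it replaces $as$ by $as/\beta$. So we may assume that $\beta=1$. Since $D^\pm(\La\times\Z^2)=D^\pm(\La)$, the conditions in (a) and (b) are necessary by Proposition \ref{prop_bl}.

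For $f\in L^2(\R^2)$, write $f_y=(f(y+n))_{n\in\Z^2}$. Periodization and Parseval's identity give
\[
\sum_{\lambda\in\La}\sum_{k\in\Z^2}\Big|\int_{\R^2}f(x)\,g_a(x-\lambda)\,e^{-2\pi ik\cdot x}\,dx\Big|^2=\int_{[0,1)^2}\|A_{\La-y}f_y\|^2\,dy,
\]
while $\|f\|_2^2=\int_{[0,1)^2}\|f_y\|^2dy$. Hence the system is a frame if the operators $A_{\La-y}$ are uniformly bounded below. Part (a) now follows from Theorem \ref{th_main}(a). Part (c) follows from Theorem \ref{th_narrow}, because a subset of a grid with positive lower density is itself a grid.

Similarly, let $(c_{\lambda,k})$ be finitely supported, and set $m_\lambda(y)=\sum_kc_{\lambda,k}e^{2\pi ik\cdot y}$. Then
\[
\Big\|\sum_{\lambda\in\La}m_\lambda\,g_a(\cdot-\lambda)\Big\|_2^2=\int_{[0,1)^2}\big\|A^T_{\La-y}\,(m_\lambda(y))_{\lambda}\big\|^2\,dy,
\]
while $\|c\|^2=\int_{[0,1)^2}\sum_\lambda|m_\lambda(y)|^2dy$. Thus part (b) follows from Theorem \ref{th_main}(b).
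\end{proof}

\section{Postponed proofs}\label{sec_post}

\begin{proof}[Proof of Proposition \ref{prop_weak}]
We treat both parts together. Let $A:\ell^2(V)\to\ell^2(U)$ denote $A_{\La+y}$ or its transpose, so that $U$ and $V$ are the sets $\La+y$ and $\Z^2$ in some order. There is $C$, independent of $y$, such that $\sum_{v\in V}e^{-|x-v|}\le C$ for all $x\in\R^2$.

Suppose that $c\ne0$ and $\|Ac\|\le\delta\|c\|$, where $\delta>0$. The positive function
\[
m(v)=\sum_{v'\in V}|c_{v'}|^2e^{-|v'-v|}+\delta^{-2}\sum_{u\in U}|(Ac)_u|^2e^{-|u-v|}
\]
satisfies $\sum_{v\in V}m(v)\le2C\|c\|^2$. So there is $v_0\in V$ with $0<m(v_0)\le2C|c_{v_0}|^2$. After translating $U$ and $V$ by the same integer vector and normalizing $c$, we may assume that $v_0\in[0,1]^2$ and $c_{v_0}=1$. Then
\begin{equation}\label{eq_local}
|c_v|^2\le2Ce^{|v-v_0|},\qquad|(Ac)_u|^2\le2C\delta^2e^{|u-v_0|},\qquad v\in V,\ u\in U .
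\end{equation}

If there is no uniform lower bound, then we can do this for a sequence of translates of $\La$ with $\delta\to0$. Along a subsequence, these translates converge weakly to some $\La'\in W(\La)$, the points $v_0$ converge, and the measures $\sum_vc_v\delta_v$ converge vaguely. By uniform separation and \eqref{eq_local}, the limit measure is given by a moderate sequence on $\Z^2$, respectively on $\La'$, with one entry equal to $1$. The Gaussian decay of the matrix entries allows us to pass to the limit in the second inequality of \eqref{eq_local}. Hence the limit sequence is annihilated by $A_{\La'}$, respectively by $A^T_{\La'}$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_min}]
Set $r_1=t_1-\min I$ and $r_3=t_1-t_0$, and fix $r_2\in(r_1,r_3)$. Let $z_1,\dots,z_m$ be the zeros of $\Phi$ in the disc $\mathbb D=\{|z-t_1|<r_2\}$, repeated according to multiplicity. By Jensen's formula, $m\le2C_0N/\log(r_3/r_2)$. Write
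\[
\Phi(z)=\Psi(z)\prod_{j=1}^m\frac{r_2(z-z_j)}{r_2^2-(\overline{z_j}-t_1)(z-t_1)} .
\]
The factors in the product have modulus $1$ on $\partial\mathbb D$. Hence $C_0N-\log|\Psi|$ is a non-negative harmonic function on $\mathbb D$, whose value at $t_1$ is at most $2C_0N$. By Harnack's inequality, it is at most $2C_0N(r_2+r_1)/(r_2-r_1)$ on $I$.

If $t\in I$ and $|t-z_j|\ge\delta$ for all $j$, then each factor in the product has modulus at least $\delta/(2r_2)$ at $t$. Therefore $|\Phi(t)|\ge(\delta/e)^{C_1N}$ for a suitable $C_1$, which we also take so large that $m\le C_1N$. The remaining points of $I$ lie in the intervals of length $2\delta$ centered at the points $\operatorname{Re}z_j$.
\end{proof}

\end{document}
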